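# Pseudo-Anosov maps with a giant Bernoulli component on SU(2) character varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed surface of genus at least two and every ε > 0, we construct a single pseudo-Anosov mapping class whose action on the SU(2) character variety is Bernoulli, with no zero Lyapunov exponent, on an invariant set of measure greater than 1 − ε. In particular it has positive metric entropy. The same holds in positive genus with boundary, including every level −2 < ℓ < 2 of the once-punctured torus.

## 1. Introduction

Let Σ be a compact oriented surface of genus $g\ge1$ with $s\ge0$ boundary components and $\chi(\Sigma)<0$. Prescribe a trace in $(-2,2)$ on each boundary component. Let $X$ be the space of conjugacy classes of irreducible representations $\pi_1\Sigma\to \mathrm{SU}(2)$ with these boundary traces. It is a symplectic manifold of dimension $2d$, where $d=3g-3+s$. Let μ be its normalized volume.

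Goldman [G2] proved that the mapping class group acts ergodically on $(X,\mu)$. Forni, Goldman, Lawton and Matheus [FGLM1] study whether a single element suffices.

**Previous results.** The known answers are negative.

* On the once-punctured torus, every pseudo-Anosov class is non-ergodic on some level [Br, FGLM1]. There is also an SU(3) example [FGLM1].
* Saadi found pseudo-Anosov classes with invariant rational functions, on the closed non-orientable surface of genus four [Sa1] and the closed orientable surface of genus two [Sa2].

In the other direction, hyperbolic classes are ergodic on the abelian level ℓ = 2 of the punctured torus, where the action is a quotient of a linear one. Nonzero exponents are known at certain representations fixed by Veech groups [FGLM2], which form a null set. To my knowledge, no mapping class was known to have positive metric entropy, or an ergodic component of positive measure, on any of the spaces $(X,\mu)$ above.

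The model for this difficulty is the standard map of the two-torus. OpenAI [O] recently proved that it has positive metric entropy for large parameters, and Slijepčević [Sl] found the asymptotics of the entropy. These results are two-dimensional, and they give an ergodic component of positive but unspecified area.

**Theorem A.** *There are pants decompositions $\mathcal P_1,\dots,\mathcal P_p$ of Σ, with $3\mid p$, with the following property. Let $\tau_j$ be the product of the Dehn twists about the curves of $\mathcal P_j$. For an integer $M$ put*
$$(n_1,n_2,n_3,n_4,\dots)=(M^2,M^3,M^4,M^2,\dots),\qquad f_M=\tau_p^{n_p}\circ\cdots\circ\tau_1^{n_1}.$$
*For all large $M$, the class $f_M$ is pseudo-Anosov and has an invariant set $\Omega_M\subset X$ such that:*

1. *$\mu(\Omega_M)\to1$ as $M\to\infty$;*
2. *$f_M|\Omega_M$ is Bernoulli, in particular ergodic and mixing;*
3. *on $\Omega_M$, $d$ Lyapunov exponents equal $(3p+o(1))\log M$ and the other $d$ equal $-(3p+o(1))\log M$.*

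*Moreover $h_\mu(f_M)=(3pd+o(1))\log M$.*

**Theorem B.** *On each level $-2<\ell<2$ of the once-punctured torus, with standard curves $a,b$, these conclusions hold for*
$$f_M=\tau_b^{M^4}\tau_a^{M^3}\tau_b^{M^2}\tau_a^{M^4}\tau_b^{M^3}\tau_a^{M^2}.$$

So one element does suffice, up to a set of arbitrarily small measure. I do not prove that $\mu(\Omega_M)=1$ for any $M$, and the threshold for $M$ is not effective.

**Method.** Three ideas come from [O]: measure the deficit from maximal growth, show that long cancellations are rare by comparing oscillations at matched scales, and decouple the two ends of a stretch of fast growth. No result of [O] or [Sl] is used.

The new ingredients work in every dimension and allow singularities. Lipschitz approximate first integrals decouple past and future at all scales at once (§4), and they also produce the giant component. The non-palindromic exponents 2, 3, 4 prevent the oscillations of past and future from matching (§5). A short quadratic inequality replaces the multiscale balance of [O, Sl] (§6). A jet argument supplies pants decompositions in general position (§7).

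## 2. A theorem on strong twists

Let $X$ be a real-analytic $2d$-manifold with a smooth probability measure μ. Suppose we are given charts indexed by $j\in\mathbb Z/p$, where $3\mid p$. Each is an analytic diffeomorphism
$$(I_j,\varphi_j):X_j\to B_j\times\mathbb R^d/L_j .$$
Here $X_j$ is open of full measure, $B_j\subset \mathbb R^d$ is open and bounded, and $L_j$ is a lattice. Assume $\mu=c\,dI\,d\varphi$ in every chart, with the same $c$. Define $\tau_j(I,\varphi)=(I,\varphi+I)$ in chart $j$. We make three hypotheses.

**(H1)** There are an open set $U\subset\bigcap X_j$ of full measure and a $C^1$ function $\rho:U\to(0,1)$ with $\log\rho\in L^1$, such that the following hold for $z\in U$ in every chart. The real $\rho(z)$-ball about $z$ lies in $U$, and $|\nabla\log\rho(z)|\le1/\rho(z)$. The changes of chart extend holomorphically to the complex $\rho(z)$-ball, with derivative of norm at most $1/\rho(z)$.

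**(H2)** Almost every $z\in U$ is *good*, meaning the following. For every $j$ and each sign, the plane $\ker dI_{j\pm1}$ is, near $z$ in chart $j$, a graph $\{d\varphi=S\,dI\}$. For every nonzero row vector $u$ and all nonzero $v,\xi\in\mathbb R^d$, the germ $t\mapsto uS(z+(0,t\xi))v$ is not a polynomial of degree at most 600.

**(H3)** A function which, for each $j$, is a.e. a function of $I_j$ is a.e. constant.

**Theorem 2.1.** *Define $f_M$ as in Theorem A. There are invariant sets $\Omega_M$ satisfying (1) and (3) on which every power of $f_M$ is ergodic. The integral over $X$ of the sum of the positive exponents is $(3pd+o(1))\log M$.*

Sections 3–6 prove this theorem.

**Conventions.** We fix a small $\delta>0$ depending only on $d$, so small that every exponent written $O(\delta)$ is less than $10^{-3}$ in absolute value. The integer $M$ is large. The letter $K$ denotes a compact set of good points. Terms $o(1)$ tend to zero as $M\to\infty$, uniformly in points and times; they may depend on $K$.

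## 3. The deficit

Extend $n_j$ periodically, and consider orbits $z_j=\tau_j^{n_j}(z_{j-1})$, $j\in\mathbb Z$. At $z_j$, call chart $j$ *incoming* and chart $j+1$ *outgoing*.

Probability $\mathbb P$ and expectation $\mathbb E$ refer to choosing $z_0$ according to μ and shifting the labels of the charts and exponents by an independent uniform element of $\mathbb Z/p$. This makes the process stationary. In geometric arguments the shift is fixed.

Let $A_j(I,\varphi)=(I,\varphi+n_jI)$. Its singular values are $\lambda_j^{\pm1}$, each $d$ times, with $\lambda_j\sim n_j$. Let $P_j$ be the derivative at $z_j$ of the change from the incoming to the outgoing chart, and put $w_j=\log_M(1/\rho(z_j))$. Then $|\det P_j|=1$ and $\|P_j^{\pm1}\|\le M^{w_j}$. For $a<b$ define
$$T_{a,b}=A_bP_{b-1}A_{b-1}\cdots P_{a+1}A_{a+1},\qquad \Lambda_{a,b}=\lambda_{a+1}\cdots\lambda_b,$$
$$D(a,b)=d\log_M\Lambda_{a,b}-\log_M\|\wedge^dT_{a,b}\|+(d+1)\sum_{a<j<b}w_j .$$
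Put $D=\infty$ where this is undefined. Write $T_j=T_{0,j}$ and $\Lambda_j=\Lambda_{0,j}$.

Reversing time replaces $T_{a,b}$ by its inverse and preserves $D$. Every one-sided statement therefore has a mirror image. The *bottom plane* of a matrix is the span of the input directions of its $d$ smallest singular values.

**Lemma 3.1.** *Let $a<b<c$. The constants $C$ depend only on $d$.*

*(a) $D(a,a+1)=0$ and $D(a,c)\ge D(a,b)+D(b,c)+w_b$. Hence $D(a,b)\ge\sum_{a<j<b}w_j$.*

*(b) Extending an interval by one step beyond an endpoint $x$ increases $D$ by at most $C(1+w_x)$.*

*(c) The top $d$ singular values of $T_{a,b}$ are within a factor $M^{D(a,b)}$ of $\Lambda_{a,b}$. The bottom $d$ are within that factor of $\Lambda_{a,b}^{-1}$.*

*(d) Let $\vartheta_k$ be the principal angles, in the outgoing chart at $z_b$, between the bottom planes of $T_{b,c}$ and $T_{a,b}^{-1}$. Then*
$$D(a,c)\le D(a,b)+D(b,c)+Cw_b-\textstyle\sum_k\log_M\sin\vartheta_k .$$

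*(e) As $M\to\infty$, we have $\mathbb Ew_0\to0$, and $\sup_{j\ge1}w_j/j\to0$ in probability. For fixed $n$, $\mathbb E D(0,n)\to0$.*

*Proof.* Parts (a) and (b) follow from $T_{a,c}=T_{b,c}P_bT_{a,b}$ and submultiplicativity.

For (c), put $W=\sum_{a<j<b}w_j\le D$. All singular values are at most $\Lambda_{a,b}M^W$, and the product of the top $d$ is $\Lambda_{a,b}^dM^{(d+1)W-D}$. This bounds each of the top $d$ from below. Apply the same argument to the inverse.

For (d), apply $\wedge^dT_{a,c}$ to the top input $d$-vector of $T_{a,b}$.

For (e), note that $\mathbb Ew_0=O(1/\log M)$ and $\sum_j\mathbb P(w_j>tj)\le\mathbb Ew_0/t$. The matrix $A_j/n_j$ tends to $(I,\varphi)\mapsto(0,I)$. By the transversality in (H2), $\|\wedge^dT_n\|\ge c(K,n)\Lambda_n^d$ whenever $z_1,\dots,z_{n-1}\in K$. Let $K$ exhaust the measure and use the bound from (b). ∎

We will use *greedy selection*. Suppose each point $x$ of a finite set of integers is the left endpoint of a given interval $[x,x')$. Repeatedly selecting the interval of the leftmost uncovered point gives disjoint intervals covering the set. With (a), this yields
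$$\#\{x\in[a,b): D(x,x')>t(x'-x)\text{ for some }x'\in(x,b]\}\le D(a,b)/t.\tag{3.1}$$

Call $z_0$ *$r$-regular* if $D(0,j)\le4\delta j$ for $1\le j\le r$. This implies $1/\rho(z_j)\le\Lambda_j^{O(\delta)}$ for $1\le j<r$.

**Lemma 3.2.** *Let $z_0$ be $r$-regular. Let $E$ be the bottom plane of $T_r$ and π the orthogonal projection onto $E^\perp$. For $1\le j\le r$,*
$$\|T_j|_E\|,\ \|\pi T_j^{-1}\|\le\Lambda_j^{-1+O(\delta)}.$$
*Moreover $E=\{dI=\sigma\,d\varphi\}$ with $\|\sigma\|\le1/M$.*

*Proof.* Let $E_j$ be the bottom plane of $T_j$. A unit vector $v\in E_{j+1}$ satisfies
$$|T_jv|\le M^{w_j}\lambda_{j+1}|T_{j+1}v|\le\Lambda_j^{-1+O(\delta)}.$$
By Lemma 3.1(c), $\operatorname{dist}(E_{j+1},E_j)\le\Lambda_j^{-2+O(\delta)}$. Summing gives the same bound for $\operatorname{dist}(E,E_j)$. Both estimates now follow from the singular value decomposition of $T_j$. The last assertion follows from $\|A_1|_E\|\le1$. ∎

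## 4. Past and future decouple

Work in the outgoing chart at time 0, with φ in a fixed fundamental parallelepiped.

**Lemma 4.1.** *There is a map $h^+$ into $\mathbb R^d$ such that $h^+-I$ has supremum norm and Lipschitz constant $O(1/M)$, with the following property. Let $2\le r\le\infty$, and suppose $D(0,j)\le3\delta j$ at $z$ for all $j\le r$. Then $z'=(h^+(z),0)$ satisfies, for $1\le j\le r$,*
$$|D_{z'}(0,j)-D_z(0,j)|\le1/M,\qquad |z_j'-z_j|\le\Lambda_j^{-1/2},$$
*with distance measured in the incoming chart.*

*Proof.* For $r$-regular $z$, let $\sigma_{z,r}$ be the slope from Lemma 3.2. We first show that, if $\tilde z$ is $\tilde r$-regular and $r\le\tilde r$, then
$$\|\sigma_{z,r}-\sigma_{\tilde z,\tilde r}\|\le|z-\tilde z|/M+\Lambda_r^{-1.9}.\tag{4.1}$$
Take π for $(z,r)$ and a unit vector $v$ in the bottom plane for $(\tilde z,\tilde r)$. Put $b_j=\pi T_j^{-1}\tilde T_jv$. Then $b_1=\pi v$, $|b_r|\le\Lambda_r^{-2+O(\delta)}$, and
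$$b_{j+1}-b_j=\pi T_j^{-1}(P_j^{-1}\tilde P_j-1)\tilde T_jv .$$
We have $\|P_j^{-1}\tilde P_j-1\|\le\Lambda_j^{1.2}|z-\tilde z|$. If $|z-\tilde z|\ge\Lambda_j^{-1.1}$, this holds because the left side is at most $\Lambda_j^{O(\delta)}$. Otherwise (H1) gives inductively $|z_i-\tilde z_i|\le\Lambda_i^{1+O(\delta)}|z-\tilde z|<\rho(z_i)/2$ for $1\le i\le j$, and Cauchy's estimate applies. Thus $|b_{j+1}-b_j|\le\Lambda_j^{-0.7}|z-\tilde z|$, and (4.1) follows.

Define a matrix function on $\mathbb R^d\times\mathbb R^d/L_1$, entry by entry, by
$$\sigma(y)=\inf_{(z,r)}\big(\sigma_{z,r}+\Lambda_r^{-1.9}+|y-z|/M\big),$$
truncated to $[-1/M,1/M]$. Its entries are $(1/M)$-Lipschitz. By (4.1), $\sigma(z)=\sigma_{z,r}+O(\Lambda_r^{-1.9})$ at every $r$-regular $z$. At such a point, therefore,
$$|T_j(\sigma\xi,\xi)|\le\Lambda_j^{-0.8}|\xi|\qquad(1\le j\le r).\tag{4.2}$$

Given $z=(I,\varphi)$, flow for time one along the vector field $(\sigma\xi,\xi)$ with the constant $\xi=-\varphi$. Call the endpoint $(h^+(z),0)$. Gronwall's inequality gives the bounds on $h^+-I$.

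While the moving point is $r$-regular, (4.2) and (H1) give $\|P_i^{-1}\dot P_i\|+|\dot w_i|\le\Lambda_i^{-0.8+O(\delta)}$ for $1\le i<r$. Let $\pi_j$ be the projection of Lemma 3.2 for the horizon $j\le r$. Differentiating singular values gives
$$\frac d{dt}\log\|\wedge^dT_j\|=\operatorname{tr}(\pi_jT_j^{-1}\dot T_j)=\sum_{1\le i<j}\operatorname{tr}\big(\pi_jT_i^{-1}P_i^{-1}\dot P_iT_i\big).$$
By Lemma 3.2, the $i$-th term is at most $\Lambda_i^{-0.7}$ in absolute value. So $D(0,j)$ changes by at most $1/M$. Since it starts below $3\delta j$, regularity persists along the whole path. The points $z_i$ stay in $U$ because $\rho(z_i)$ stays bounded below. Integrating (4.2) gives the last estimate. ∎

Let $h^-$ be the mirror image of $h^+$. It is close to $I_0$, whereas $h^+$ is close to $I_1$.

**Lemma 4.2.** *Along a sequence $M\to\infty$, let $u^\pm$ be uniformly bounded functions on $X$ converging weakly to $\beta^\pm$. Suppose $u^\pm-g^\pm\circ h^\pm\to0$ in measure for some measurable $g^\pm$ depending on $M$. Then $\beta^-$ is a function of $I_0$, $\beta^+$ is a function of $I_1$, and $u^-u^+\to\beta^-\beta^+$ weakly.*

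*Proof.* We may assume that the $g^\pm$ are uniformly bounded and converge weakly. The map $(I,\varphi)\mapsto(h^+,\varphi)$ is bi-Lipschitz, tends to the identity, and has Jacobian tending uniformly to 1. Changing variables shows that $\beta^+=(\lim g^+)\circ I_1$. The same argument applies to $\beta^-$.

By (H2), $(I_0,I_1)$ are coordinates near almost every point. In these coordinates $(h^-,h^+)$ tends to the identity in Lipschitz norm. After this change of variables, the product becomes $g^-(x)g^+(y)$, which converges weakly to the product of the limits. ∎

For a horizon $N\ge2$, define
$$Y_x^+=\min\Big(\delta,\max_{1\le j\le N}\frac{D(x,x+j)}j\Big),\qquad Y_x^-=\min\Big(\delta,\max_{1\le j\le N}\frac{D(x-j,x)}j\Big),$$
and write $Y^\pm=Y_0^\pm$.

**Proposition 4.3.** *For every continuous function χ, uniformly in $N$,*
$$\mathbb E[\chi(Y^-)\chi(Y^+)]=\mathbb E\chi(Y^-)\,\mathbb E\chi(Y^+)+o(1).$$

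*Proof.* Take any sequence $M\to\infty$, $N=N(M)$. Put $\bar D_r=\max_{j\le r}D(0,j)/j$. Use Lemma 3.1(e) for bounded $j$, and parts (b) and (e) for large $j$. This gives, in probability,
$$\sup_r(\bar D_{r+1}-\bar D_r)\to0,\qquad Y_{x+1}^+-Y_x^+\to0 .$$
So with probability $1-o(1)$ there is $2\le r\le N$ such that $\bar D_r\le3\delta$ and either $r=N$ or $\bar D_r\ge2\delta$. Lemma 4.1 then gives $Y^+(z)=Y^+(h^+(z),0)+o(1)$. Hence Lemma 4.2 applies to $\chi(Y^\pm)$.

Pass to a subsequence on which each $\chi(Y_j^+)$, as a function of $z_j$, has a weak limit $\beta_j$. Then $\beta_j$ is a function of $I_{j+1}$. Since $I_{j+1}(z_j)=I_{j+1}(z_{j+1})$ and $Y^+_{j+1}-Y^+_j\to0$, we get
$$\beta_j=\mathbb E_\mu[\beta_{j+1}\mid I_{j+1}].\tag{4.3}$$
Conditional expectations are orthogonal projections, and $\beta_{j+p}=\beta_j$. So all the $\beta_j$ have the same norm, and hence are equal. By (H3) they are constant. The same holds for the past. The product statement of Lemma 4.2 finishes the proof. ∎

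## 5. Long cancellations are rare

**Proposition 5.1.** *There is $\eta_0>0$, depending only on $d$, with the following property. For every $K$ there are $n_0$ and $\varepsilon_M\to0$ such that, for $a,b\ge1$ with $n=a+b\ge n_0$, the event*
$$\max\big(D(-a,0),\,D(0,b),\,w_0,\,\#\{-a<j<b:z_j\notin K\}\big)\le\eta_0n,\qquad D(-a,b)\ge\delta n\tag{5.1}$$
*has probability at most $\varepsilon_M^{\,n}$.*

Choose $t_0\in(0,1)$ so that the slopes $S$ of (H2) are analytic on the $2t_0$-neighbourhood of $K$.

**Lemma 5.2.** *For every $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. For $z\in K$, unit $u,v,\xi$, and any polynomial $q$ of degree at most 600, the $\varepsilon'$-neighbourhood of*
$$\{|t|\le t_0:|uS(z+(0,t\xi))v-q(t)|\le\varepsilon'\}$$
*has length at most ε.*

*Proof.* Take counterexamples with $\varepsilon'\to0$. Along a subsequence, $z,u,v,\xi$ converge and the sets have a Hausdorff limit of length at least ε. Interpolation near 601 points of this limit shows that the polynomials converge. The limiting analytic function equals the limiting polynomial on an infinite compact set, contradicting (H2). ∎

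The next lemma describes how a plane at time $j$, pulled back to time 0, varies along a curve.

**Lemma 5.3.** *Let $j\ge100$, and suppose $D(i,j)\le\delta(j-i)$ at $z$ for $0\le i<j$. Let $\gamma(\theta)$, $|\theta|\le\Lambda_j^{-\delta}$, be a holomorphic curve in the outgoing chart, real for real θ, with*
$$\gamma(0)=z,\qquad|\gamma'|\le\Lambda_j^\delta,\qquad R^{-1}:=|T_j\gamma'(0)|\ge\Lambda_j^{1-\delta}.$$
*Let $S_*$ and $S$ range over a fixed bounded set of matrices.*

*(a) For some unit ξ we have $RT_j\gamma'(0)=(0,\xi)+o(1)$, and $z_j(\gamma(Rt))=z_j+(0,t\xi)+o(1)$ for $|t|\le1$.*

*(b) There is a linear frame $G$, with $\|G^{\pm1}\|\le\Lambda_j^{O(\delta)}$, such that*
$$T_jG(x,y)=\Lambda_j(\sigma x,x)+\Lambda_j^{-1}(y,S_*y),\qquad\|\sigma\|\le1/M.\tag{5.2}$$
*There is also a matrix polynomial $q$ of degree at most 300, independent of $S$, such that for $|\theta|\le R\lambda_j^{0.98}$ the plane $T_j(\gamma(\theta))^{-1}\{d\varphi=S\,dI\}$ equals $G\{x=cy\}$, where*
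$$c=q(\theta)+\Lambda_j^{-2}(S-S_*+o(1)),\qquad\|q(\theta)\|\le\Lambda_j^{-0.9}.$$

*Proof.* **Frames.** Let $F=\{dI=\sigma d\varphi\}$ be the bottom plane of $T_j^{-1}$. For $0\le i<j$, define $G_i$ by
$$T_{i,j}G_i(x,y)=\Lambda_{i,j}(\sigma x,x)+\Lambda_{i,j}^{-1}(y,S_*y),$$
and put $G=G_0$. The two estimates in the mirror image of Lemma 3.2, together with $\|T_{i,j}^{\pm1}\|\le\Lambda_{i,j}^{1+\delta}$, give $\|G_i^{\pm1}\|\le\Lambda_{i,j}^{O(\delta)}$. By construction, for $1\le i<j$,
$$P_iA_iG_{i-1}=G_i\operatorname{diag}(\lambda_i,\lambda_i^{-1}).$$
Also $1/\rho(z_i)\le\Lambda_{i,j}^{O(\delta)}$ for these $i$.

**Orbits.** The unit vector $RT_j\gamma'(0)$ has preimage under $T_j$ of length at most $\Lambda_j^{-1+2\delta}$. It is therefore within $\Lambda_j^{-2+O(\delta)}$ of $F$. It follows that $R|T_i\gamma'(0)|\le\Lambda_{i,j}^{-1+O(\delta)}$.

Write $\theta=Rt$, fix $1\le m<j$, and let $t$ be complex with $|t|\le\Lambda_{m,j}^{0.99}$. The displacement of the orbit at time $i$, in the incoming chart, is
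$$\zeta_i=\theta T_i\gamma'(0)+\sum_{0\le k<i}T_{k,i}r_k .$$
Here $|r_0|\le|t|^2\Lambda_j^{-2+O(\delta)}$. For $k\ge1$ we have $|r_k|\le\Lambda_{k,j}^{O(\delta)}|\zeta_k|^2$, provided $|\zeta_k|\le\rho(z_k)/2$.

Induction gives $|\zeta_i|\le2|t|\Lambda_{i,j}^{-1+O(\delta)}\le\rho(z_i)/2$ for $i\le m$. Indeed, for $i\le m+1$ the earlier bounds make the nonlinear sum at most
$$|t|^2\Lambda_{i,j}^{-1}\sum_{k<i}\Lambda_{k,j}^{-1+O(\delta)}=o(|t|\Lambda_{i,j}^{-1}),$$
where $\Lambda_{j,j}=1$. The case $m=j-1$, $i=j$ proves (a).

**Slopes.** On the same disc, for $i\le m$, write $G_i^{-1}P_i(t)P_i^{-1}G_i=1+\mathcal E_i(t)$. Then $\epsilon_i:=\|\mathcal E_i(t)\|\le|t|\Lambda_{i,j}^{-1+O(\delta)}$, so $\sum_{i\le m}\epsilon_i=o(1)$.

Pulling back a plane $\{x=cy\}$ from frame $i$ to frame $i-1$ defines a holomorphic map $\Phi_i$ of the unit ball of matrices into itself. It satisfies
$$\Phi_i(c)=\lambda_i^{-2}(c+O(\epsilon_i)),\qquad D\Phi_i=\lambda_i^{-2}(\mathrm{Id}+O(\epsilon_i)).$$
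Put $c_0=0$ and $c_m(t)=\Phi_1\circ\dots\circ\Phi_m(0)$. Then $c_m-c_{m-1}$ is holomorphic on $|t|\le\Lambda_{m,j}^{0.99}$ and is $O(\Lambda_m^{-2}\epsilon_m)$ there.

On the smaller disc $|t|\le\lambda_j^{0.98}$, Cauchy's estimate shows that $c_m-c_{m-1}$ differs from its Taylor polynomial of degree 300 by at most $\Lambda_m^{-2}\Lambda_{m,j}^{-3}=\Lambda_j^{-2}\Lambda_{m,j}^{-1}$. Summing over $m$ gives
$$c_{j-1}=q+o(\Lambda_j^{-2}),\qquad\|c_{j-1}\|\le|t|\Lambda_j^{-1+O(\delta)}\le\Lambda_j^{-0.95}.$$

Finally, $A_j^{-1}\{d\varphi=S\,dI\}$ has slope $\lambda_j^{-2}(1-S\sigma)^{-1}(S-S_*)$ in the frame $G_{j-1}$. The derivative of $\Phi_1\circ\dots\circ\Phi_{j-1}$ is $\Lambda_{j-1}^{-2}(\mathrm{Id}+o(1))$. This proves (b). ∎

*Proof of Proposition 5.1.*

**Step 1: reduction to a line.** Let $E^+$ and $E^-$ be the bottom planes at $z_0$ of $T_{0,b}$ and $T_{-a,0}^{-1}$. By Lemma 3.1(b) and (d), there is $\kappa_0>0$, depending only on $d$, such that (5.1) with $\eta_0$ small implies $a,b\ge\kappa_0n$ and $\min_k\sin\vartheta_k\le M^{-\kappa_0n}$.

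By the pigeonhole principle, one of the $d$ numbers $\kappa=\kappa_0(\delta/8)^m$, $0\le m<d$, has the following property. Each $\sin\vartheta_k$ is either *small*, at most $M^{-\kappa n}$, or *large*, at least $M^{-\delta\kappa n/8}$. At least one is small. We take $\eta_0$ much smaller than $\delta\kappa$ for all these values of κ.

By compactness there is a fixed finite set of unit vectors such that, for any two $d$-planes, one of the vectors has distance at least $c(d)>0$ from both. Choose such a vector ν for $E^\pm$, in the outgoing chart. Put
$$\omega_j^+=\log_M|T_j\nu|,\qquad\omega_j^-=\log_M|T_{-j,0}^{-1}P_0^{-1}\nu|,\qquad R_j^\pm=M^{-\omega_j^\pm}.$$
Lemma 3.1(c) at the endpoints, and the upper bounds on growth over subintervals, give
$$\omega_j^\pm=3j+O(\eta_0n).\tag{5.3}$$

Call $0<j<b$ *nice* if $z_j\in K$ and every subinterval of $[0,b]$ with endpoint $j$ has deficit at most δ times its length. Define nice past times symmetrically. By (3.1), only $O(\eta_0n/\delta)$ times are not nice. For nice $j\le b/2$,
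$$T_jE^+=\{d\varphi=(S(z_j)+o(1))\,dI\}.\tag{5.4}$$
To see this, note that $T_{j,b}$ has norm at most $\Lambda_{j,b}^{-1}M^{2\eta_0n}\le1$ on $P_jT_jE^+$. So this plane is within $o(1)$ of the bottom plane of $T_{j,b}$. By Lemma 3.2 it is within $o(1)$ of $\ker dI_{j+1}$.

Call an integer $\ell\in[\kappa n/8,\kappa n/4]$ *admissible* if on each side there is a run of nice times $j,\dots,j+9$ with $\omega^\pm_j\le\ell<\omega^\pm_{j+1}$. By (5.3), every ℓ in this range is crossed at some step on each side. The step after $j$ crosses at most $6+w_{\pm j}$ integers. Hence only $O(\eta_0n/\delta)$ integers in the range fail to be admissible, and at least $\kappa n/10$ are admissible.

Divide the event (5.1) into at most $C8^n$ classes by fixing κ, the number $k<d$ of large angles, ν, the nice times and the admissible integers. Let $Z$ be the intersection of one class with a line of direction ν in a fundamental domain. Let $Z_\ell$ be its $M^{-\ell}$-neighbourhood in that line. We will prove that
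$$|Z_{\ell+11}|\le o(1)\,|Z_\ell|\qquad\text{for admissible }\ell.\tag{5.5}$$
This can be applied at $\kappa n/110$ or more values of ℓ that are 11-separated. Summing over the classes and using Fubini's theorem then gives the proposition.

**Step 2: a scalar relation on $Z$.** Fix an admissible ℓ and put $\Lambda=M^\ell$. Parametrize the line by arclength θ, with $\theta=0$ at any chosen point of $Z$. By (5.3), all times $j$ in the two runs at this point satisfy $\Lambda_j=\Lambda^{1+O(\delta)}$, and (5.4) and Lemma 5.3 apply to them. On the past side the line becomes a holomorphic curve in the incoming chart, which is allowed because $w_0\le\eta_0n$.

Choose orthonormal coordinates in which $E^\pm$ are graphs of matrices $\sigma^\pm$, of norm bounded in terms of $d$. Arrange that $H=\sigma^+-\sigma^-$ is diagonal at $\theta=0$, with nonnegative decreasing entries. The singular values of $H$ are comparable to the sines of the principal angles. Consider the following entry of a Schur complement:
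$$\Psi(H)=H_{dd}-H_{d,\le k}(H_{\le k,\le k})^{-1}H_{\le k,d}.$$
It is holomorphic and bounded within $c\Lambda^{-\delta}$ of $H(0)$, and its differential at $H(0)$ is $dH_{dd}$. If $\theta\in Z$ and $\|H(\theta)-H(0)\|\le\Lambda^{-0.8}$, block elimination bounds the Schur complement by a constant times the $(k+1)$-st singular value of $H(\theta)$. Thus
$$\Psi(H(\theta))=O(\Lambda^{-4}).\tag{5.6}$$

At $\theta=0$, let $v^+\in E^+$ be the vector lying over the last basis vector. Let $u^+$ be the covector given by the last defining equation of the graph $E^+$. For $j$ in the future run, let $S_*$ be the slope of $T_jE^+$ at $\theta=0$, and write
$$T_jv^+=(v_j^+,S_*v_j^+),\qquad u^+T_j^{-1}=u_j^+(d\varphi-S_*dI).$$
Put $\alpha_j^+=|u_j^+||v_j^+|$. Then $\alpha_j^+\ge\Lambda^{-2-O(\delta)}$. By (5.2), moving the plane to $G\{x=cy\}$ changes $\sigma^+_{dd}$, to first order, by $\Lambda_j^2\,u_j^+(1-S_*\sigma)\,c\,v_j^+$. Define $u_i^-,v_i^-,\alpha_i^-$ symmetrically for $i$ in the past run.

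Fix such $j$ and $i$. Regard Ψ as a function of θ and of the two slopes $c^\pm$ from Lemma 5.3. It is bounded and holomorphic on a polydisc of radius $\Lambda^{-O(\delta)}$.

Let $\theta\in Z$ lie in the range of Lemma 5.3(b) for both sides. Since the nice times are fixed on $Z$, (5.4) holds at θ. So the lemma computes $c^\pm$, and (5.6) applies. Expand Ψ to second order, and replace $c^\pm$ by $q^\pm(\theta)$ in the quadratic terms. The total error is $O(\Lambda^{-2.5})$. We obtain a polynomial $q$ of degree at most 600 such that, for all these θ,
$$u_j^+S(z_j(\theta))v_j^+-u_i^-S(z_{-i}(\theta))v_i^-=q(\theta)+o(\alpha_j^++\alpha_i^-).\tag{5.7}$$
In each term, $S$ is the slope of the next torus in the corresponding direction of time. Both slopes are bounded, because the two points lie in $K$.

**Step 3: the two sides cannot match.** Along the future run,
$$\omega_j^+-\omega_{j-1}^+=\log_Mn_j+o(1),\qquad\alpha_j^+\asymp n_j^{-2}\alpha_{j-1}^+,$$
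with constants depending on $K$. The first relation follows from Lemma 5.3(a) and transversality at $z_{j-1}$. For the second, pulling $(v,S_*v)$ or $u(d\varphi-S_*dI)$ back by $A_j$ multiplies its norm by a factor comparable to $n_j$. The past run behaves in the same way.

Hence $\alpha_j^\pm\asymp C^\pm(R_j^\pm)^2$ along the two runs, for some positive numbers $C^\pm$. Assume $C^+\ge C^-$; the other case is symmetric.

The future run has three consecutive values $\omega_j^+$ in $(\ell,\ell+10)$, and the values of the past run span an interval containing $[\ell,\ell+22]$. *One of these three future values is at distance more than $1/5$ from every value of the past run.* Otherwise two consecutive future gaps would equal two adjacent sums of past gaps, since all gaps are integers up to $o(1)$. A sum of two or more gaps is at least 5, so both sums would be single gaps. But the future gaps occur in the cyclic order 2, 3, 4, and the past gaps in the reverse order.

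Take this $j$, and take $i$ with $\omega_{i-1}^-+\frac15<\omega_j^+<\omega_i^--\frac15$. Then $\alpha_i^-=o(\alpha_j^+)$. The past range in Lemma 5.3(b) has radius at least $R_{i-1}^-M^{-0.09}$, which exceeds $R:=R_j^+$.

Divide (5.7) by $\alpha_j^+$ and use Lemma 5.3(a). For fixed unit vectors $u,v,\xi$ and a polynomial $\tilde q$ of degree at most 600, we get
$$uS(z_j+(0,t\xi))v=\tilde q(t)+o(1)\qquad\text{whenever }Rt\in Z,\ |t|\le t_0 .$$
Since $M^{-\ell-10}\le R\le M^{-\ell}$, Lemma 5.2 shows that the $M^{-\ell-11}$-neighbourhood of $Z\cap[-t_0R,t_0R]$ has length $o(R)$.

Every point of $Z$ is the centre of such an interval, and these intervals lie in $Z_\ell$. A subcover of $Z$ with bounded overlap gives (5.5). ∎

## 6. Proof of Theorem 2.1

Put $e_N=\mathbb ED(0,N)/N$. We first show that $\sup_Ne_N\to0$. In this section the constants $C$ and η do not depend on $K$, $M$ or $N$.

**Step 1: a maximal inequality.** For $t>0$,
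$$\mathbb P(Y^\pm>t)\le4e_N/t.\tag{6.1}$$
For witnessing intervals of length at most $N/2$, apply (3.1) on $[0,N]$ and use stationarity. A longer witness forces $D(0,N)>tN/2$, and Markov's inequality applies.

**Step 2: cutting at regular times.** Call $0<x<N$ a *cut* if $Y_x^-,Y_x^+<\delta$ and $z_x\in K$. By Lemmas 3.2 and 3.1(d), a cut satisfies
$$D(a,b)\le D(a,x)+D(x,b)+o(1)\qquad(0\le a<x<b\le N).$$
Split $[0,N]$ successively at all cuts. On the pieces use $D(a,b)\le C\sum_{a<j<b}(1+w_j)$. This gives
$$e_N\le C\big(\mathbb P(Y^-=\delta)+\mathbb P(Y^+=\delta)+\mu(X\setminus K)\big)+o(1).\tag{6.2}$$

**Step 3: a deficit is usually seen from both sides.** For a small fixed $\eta\in(0,\delta)$, we claim that
$$\mathbb P(Y^\pm=\delta)\le\eta^{-1}\big(\mathbb P(Y^->\eta,\ Y^+>\eta)+\mu(X\setminus K)\big)+o(1).\tag{6.3}$$
By symmetry it is enough to treat $Y^+$. Greedily cover the times $x\in[0,L)$ with $Y_x^+=\delta$ by disjoint intervals $[a,b)$, each of length $n=b-a\le N$ and with $D(a,b)\ge\delta n$. Enlarge $n_0$ so that $n_0\ge1/\eta$. Each interval is of at least one of four types.

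1. At least $\eta n$ of its interior times satisfy $Y_x^-,Y_x^+>\eta$.
2. $\sum_{a<j<b}(w_j+1_{z_j\notin K})>\eta n$.
3. $n<n_0$.
4. $n\ge n_0$, and (5.1) holds on $[a,b]$, centred at some interior time.

Indeed, suppose the first three fail. Let $x$ be the last time with $D(a,x)\le\eta n$, and let $y\ge x$ be the first time with $D(y,b)\le\eta n$. Every time strictly between them has $Y^-,Y^+>\eta$, so $y-x\le\eta n+1$. Lemma 3.1(b) gives $D(x,b)\le C\eta n$. This is type 4 if $C\eta\le\eta_0$.

Take the expected total length of each type, divide by $L$, and let $L\to\infty$. Types 1 and 2 contribute at most the right side of (6.3). Type 3 contributes $o(1)$ by Lemma 3.1(e). Type 4 contributes at most $\sum_nn^2\varepsilon_M^{\,n}=o(1)$ by Proposition 5.1. This proves (6.3).

**Step 4: the quadratic inequality.** Apply Proposition 4.3 to a cutoff χ that vanishes below $\eta/2$ and equals 1 above η. With (6.1), this gives $\mathbb P(Y^->\eta,\ Y^+>\eta)\le Ce_N^2+o(1)$. Substitute into (6.3) and (6.2), and let $K$ exhaust the measure. We obtain
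$$e_N\le Ce_N^2+o(1)\qquad\text{uniformly in }N.$$
So each $e_N$ is either $o(1)$ or greater than $1/(2C)$. By Lemma 3.1, $e_N\to0$ for fixed $N$, and $|e_{N+1}-e_N|=O(1/N)$. The sequence cannot cross the gap, and therefore
$$\sup_Ne_N\to0.\tag{6.4}$$

**Step 5: the giant component.** By (6.1) and (6.4), the hypothesis of Lemma 4.1 holds with $r=\infty$, in both time directions, with probability $1-o(1)$. Two such points with the same value of $h^+$ are forward asymptotic. Two with the same value of $h^-$ are backward asymptotic.

Let $E_M$ be any set invariant under some power of $f_M$, and let $u_j$ be the indicator of its image at time $j$. We use Hopf's argument. The function $u_j$ is an a.e. limit of limiting Birkhoff averages, for that power, of compactly supported continuous functions. So, off a null set, it takes equal values at forward asymptotic points, and likewise at backward asymptotic points.

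Lemma 4.2 therefore applies at each time $j$ with $u^-=u^+=u_j$. Any subsequential weak limits $\beta_j$ are functions both of $I_j$ and of $I_{j+1}$, and they satisfy $\beta_j^2=\beta_j$. Equation (4.3) holds as before, and now gives $\beta_j=\beta_{j+1}$. By (H3), $\beta_0$ is the constant 0 or 1.

Thus, uniformly over all sets invariant under a power of $f_M$, the measure is $o(1)$ or $1-o(1)$. For large $M$ the invariant sets of small measure are closed under countable unions. The complement $\Omega_M$ of one of maximal measure is an ergodic component of measure $1-o(1)$.

If some power of $f_M$ were not ergodic on $\Omega_M$, then $\Omega_M$ would split into at least two cyclically permuted pieces of equal measure. A union of pieces would have relative measure in $[1/3,1/2]$, which is impossible.

**Step 6: exponents.** The derivative cocycle and its inverse are log-integrable by (H1). By Kingman's theorem, $e(z)=\lim D(0,n)/n$ exists a.e., and by (6.4) its integral is $o(1)$. By Lemma 3.1(c), $d$ exponents of $f_M$ at $z$ lie within $p\,e(z)\log M$ of $\log\Lambda_p=3p\log M+o(1)$. The other $d$ lie within the same distance of $-\log\Lambda_p$. Integrating over $\Omega_M$, where the exponents are constant, and over $X$ completes the proof. ∎

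## 7. Character varieties

Now let $X$ be as in §1. By a *curve* we mean an essential, non-peripheral simple closed curve. We use the following standard facts; see [G1, G2, GX, JW] and, for the last, [FM].

* $X$ is a connected, semialgebraic, real-analytic symplectic manifold of finite volume. The mapping class group acts ergodically. The differentials of the traces of curves span the cotangent space almost everywhere.
* For a curve $c$, put $\theta_c=\arccos(\frac12\operatorname{tr}_c)$. With the usual normalization, its Hamiltonian flow $\Phi_c^t$ on $\{0<\theta_c<\pi\}$ is the $2\pi$-periodic twist flow. The Dehn twist acts by $z\mapsto\Phi_c^{\theta_c(z)}(z)$.
* For a pants decomposition $\mathcal P$, the $d$ functions $I=(\theta_c)_{c\in\mathcal P}$ Poisson commute. The set where every pair of pants is irreducible is open of full measure. On it, $I$ is a submersion, and each fibre is a single orbit $\mathbb R^d/L$ of the twist flows, for a fixed lattice $L\supset2\pi\mathbb Z^d$.
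* Modulo boundary twists, which act trivially, the mapping class group is generated by twists about finitely many nonseparating curves. These can be chosen with connected union, any two meeting at most once.

Choose a section of $I$ that is semialgebraic in the traces, and delete a closed lower-dimensional semialgebraic subset of the base so that it is analytic. Flow times from this section give a chart as in §2. In this chart the multitwist about $\mathcal P$ is $(I,\varphi)\mapsto(I,\varphi+I)$.

**Lemma 7.1.** *Any finite collection of these charts satisfies (H1).*

*Proof.* View $x=(I,\varphi)$ in the real algebraic torus $\mathbb R^{2d}/2\pi\mathbb Z^{2d}$. The parametrization of $X$ by $x$ is semialgebraic and finite-to-one. For two charts, the pairs $(x,x')$ representing the same point form a semialgebraic set of dimension $2d$. So each $y=e^{ix'_k}$ satisfies a nontrivial polynomial equation whose coefficients are trigonometric polynomials in $x$. We may take this equation squarefree, with nonzero constant term.

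Let $\Delta(x)$ be the product, over $k$, of the leading coefficients, constant coefficients and discriminants. Multiply it by a nonzero trigonometric polynomial vanishing on the boundary of the overlap. Then multiply by its finitely many $L$-translates, so that it is a function on the chart.

On the complex ball of radius $c|\Delta(x)|$ we have $|\Delta|\ge|\Delta(x)|/2$. There $y^{\pm1}$ are holomorphic and $O(|\Delta(x)|^{-1})$. So the change of chart extends holomorphically, with derivative $O(|\Delta(x)|^{-3})$ on the half ball.

Take $\rho=c\prod|\Delta|^C$, the product being over ordered pairs of charts, with $c$ small and $C$ large. Let $U$ be the set where ρ is defined and positive. The logarithm of the modulus of a nonzero trigonometric polynomial is integrable, so (H1) holds. ∎

To obtain (H2), we formulate an algebraic version of it. Let $I,J$ be two $d$-tuples of functions, each tuple Poisson commuting. Where the matrix $(\{I_k,J_l\})$ is invertible, complete $I$ to canonical coordinates $(I,\varphi)$ and write $\ker dJ=\{d\varphi=S\,dI\}$. Call $(I,J)$ *$m$-generic* at $z$ if this matrix is invertible at $z$ and the forms
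$$(u,v,\xi)\mapsto u\,(\xi\cdot\partial_\varphi)^kS(z)\,v,\qquad600<k\le m,\tag{7.1}$$
have no common zero in $(\mathbb C^d\setminus0)^3$.

A change of coordinates of the form $(\tilde I(I),A(I)\varphi+b(I))$ changes $S$, along a fibre, by constant invertible factors and an added affine function of φ. This does not affect the condition. So genericity of the *trace* maps of two pants decompositions implies the condition in (H2) for that ordered pair of charts.

Genericity is a Zariski-open condition on the $(m+1)$-jets of $I$ and $J$. To see this, let $V_\xi$ be the Hamiltonian field of $\xi\cdot I$. Let $W_v$ be the combination of the Hamiltonian fields of the $J_l$ with $dI(W_v)=v$. Up to an invertible change of $u$, the forms (7.1) are
$$u\cdot dJ\big((\operatorname{ad}V_\xi)^kW_v\big).$$
In any Darboux chart, their coefficients are polynomials in the jets divided by powers of $\det\{I_k,J_l\}$. Elimination theory gives the claim. Since $X$ is connected and traces are analytic, a pair of trace maps that is $m$-generic somewhere is $m$-generic almost everywhere.

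**Proposition 7.2.** *Given finitely many pants decompositions $\mathcal R_i$, there are a pants decomposition $\mathcal Q$ and an integer $m$ such that all the pairs of trace maps $(\mathcal R_i,\mathcal Q)$ and $(\mathcal Q,\mathcal R_i)$ are $m$-generic almost everywhere.*

*Proof.* We choose $z$ outside countably many null sets. In particular, $z$ lies in all the charts, every $\theta_c(z)/\pi$ is irrational, and the $d\theta_c$ span at $z$. Also, every bracket $\{\operatorname{tr}_c,\operatorname{tr}_{c'}\}$ that is not identically zero is nonzero at $z$.

Put $x_c=\theta_c-\theta_c(z)$. Let $\mathfrak l$ be the Lie algebra of germs at $z$ generated by the $x_c^2$ under the Poisson bracket. Let $\mathfrak l_k\subset\operatorname{Sym}^kT_z^*X$ be its space of leading terms of degree $k$.

**Step 1: $\mathfrak l_k=\operatorname{Sym}^k$ for $k=2$ and for infinitely many other $k$.** Suppose the curves $a,b$ meet once. Along the twist flow of $a$,
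$$\cos\theta_b=R\cos(t+t_1).$$
Here $0<R<1$ almost everywhere. Indeed, $R=0$ forces $\operatorname{tr}_b=0$, and $R=1$ forces the boundary of the torus spanned by $a,b$ to have trace 2. In particular $\{\theta_a,\theta_b\}(z)\ne0$.

Every curve has nonzero bracket with one of the generating curves. Otherwise its trace would be invariant under the mapping class group, and hence constant. So the graph joining $c$ to $c'$ when $\{\theta_c,\theta_{c'}\}(z)\neq0$ is connected.

For linear forms $x,y,w$ we have
$$\{x^2,y^2\}=4\{x,y\}xy,\qquad\{xy,w^2\}=2\{y,w\}xw+2\{x,w\}yw .$$
Induction along paths in the graph shows that $\mathfrak l_2$ contains every product $d\theta_c\,d\theta_{c'}$. So $\mathfrak l_2=\operatorname{Sym}^2=\mathfrak{sp}(2d)$. Since $\operatorname{Sym}^k$ is irreducible under this algebra, each $\mathfrak l_k$ is zero or everything.

It remains to show that $\mathfrak l$ is infinite-dimensional. Restrict the functions $x_c^2$, for $c=\tau_a^n(b)$, to the $a$-orbit of $z$. They become
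$$(F(t+s_n)-F(s_n))^2,\qquad F(t)=\arccos(R\cos t),\quad s_n=t_1\pm n\theta_a(z).$$
These are holomorphic for $|\operatorname{Im}t|<\operatorname{arccosh}(1/R)$. On the boundary of this strip they have square-root singularities exactly where $\operatorname{Re}t\in-s_n+\pi\mathbb Z$. These sets are disjoint for different $n$, so the functions are linearly independent.

**Step 2: genericity after a local change.** Let $I,J$ be the trace maps of two pants decompositions. We find a composition $g$ of Hamiltonian flows of elements of $\mathfrak l$ such that $(I,J\circ g)$ is $m$-generic at $z$ for some $m$.

Using $\mathfrak l_2$, first make the two foliations transverse. Choose canonical coordinates centred at $z$ with $S(z)=0$. Let $H\in\mathfrak l$ have leading term $H_k$ of degree $k>602$. Its time-one map changes $S$ by $\pm\partial_I^2H_k$, plus terms of order at least $k-1$. So the forms (7.1) of order less than $k-2$ are unchanged.

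Suppose $\mathfrak l_k=\operatorname{Sym}^k$. The choices $H_k=(\mathbf a\cdot I)^2(\mathbf b\cdot\varphi)^{k-2}$ let us add to the form of order $k-2$ any real linear combination of the forms
$$(\mathbf a\cdot u)(\mathbf a\cdot v)(\mathbf b\cdot\xi)^{k-2},\qquad\mathbf a,\mathbf b\in\mathbb R^d .$$
These have no common zero in $(\mathbb{CP}^{d-1})^3$. For a general choice, the new form vanishes identically on no irreducible component of the common zero set of the earlier forms. So that set drops in dimension. After at most $3d-2$ increasing values of $k$, it is empty.

Now fix $J$, and let $I^i$ be the trace map of $\mathcal R_i$. Genericity of $(J\circ g,I^i)$ is equivalent to that of $(J,I^i\circ g^{-1})$, so it can also be achieved. Take $m$ large. Let $\mathcal G$ be the connected Lie group of $(m+1)$-jets at $z$ generated by the flows of the $x_c^2$. It contains the jets of all flows of elements of $\mathfrak l$. Each of our finitely many conditions holds outside a proper analytic subset of $\mathcal G$, so some $g\in\mathcal G$ satisfies all of them.

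**Step 3: passing to a mapping class.** By Zariski openness and a cutoff near $z$, there is a function Θ on the bundle of $(m+1)$-jets of maps $X\to\mathbb R^d$ with three properties:

* it is continuous, and polynomial of bounded degree on fibres;
* its nonvanishing implies all the required genericity conditions against the $I^i$;
* it is nonzero on the jet of $J\circ g$ at $z$.

Let $\mathcal Z$ be the set of jets ι at $z$ such that $\Theta(\iota\circ h)=0$ for every mapping class $h$. We claim that $\mathcal Z$ is $\mathcal G$-invariant.

The flow of $x_c^2/2$ is $\Psi^t(y)=\Phi_c^{tx_c(y)}(y)$. Its jet at $z$ is polynomial in $t$, and $\tau_c^n=\Psi^n\circ\Phi_c^{n\theta_c(z)}$. For $\iota\in\mathcal Z$ and any $h$, consider
$$(t,s)\mapsto\Theta(\iota\circ\Psi^t\circ\Phi_c^s\circ h).$$
This is polynomial in $t$, with coefficients continuous in $s\in\mathbb R/2\pi\mathbb Z$. It vanishes at $(n,n\theta_c(z))$ for every $n$. Since $\theta_c(z)/\pi$ is irrational, its top coefficient vanishes identically, and by induction so do all the others. Taking $s=0$ proves the claim.

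The jet of $J\circ g$ is not in $\mathcal Z$, so neither is the jet of $J$. Hence, for some mapping class $h$, the map $J\circ h$ satisfies all the conditions at one point, and therefore almost everywhere. It is the trace map of a pants decomposition $\mathcal Q$. ∎

*Proof of Theorem A.* Extend each generating curve to a pants decomposition, obtaining $\mathcal R_1,\dots,\mathcal R_r$. Take $\mathcal Q$ from Proposition 7.2. Let $\mathcal P_1,\dots,\mathcal P_p$ be the list $\mathcal R_1,\mathcal Q,\dots,\mathcal R_r,\mathcal Q$, repeated three times.

Hypothesis (H1) is Lemma 7.1, and (H2) is Proposition 7.2. A function of each $I_j$ is invariant under all the generating twists, so (H3) follows from Goldman's theorem. Theorem 2.1 gives (1), (3), and the ergodicity of all powers of $f_M$ on $\Omega_M$.

If $f_M$ were not pseudo-Anosov, some power would fix a curve $c$, by the Nielsen–Thurston classification. That power would preserve $\theta_c$, whose level sets are null. This contradicts its ergodicity on $\Omega_M$.

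For the remaining claims we use Pesin theory for maps with singularities. It applies to a volume-preserving $C^2$ diffeomorphism defined off a singular set, under two conditions: the $t$-neighbourhood of that set has volume $O(t^a)$ for some $a>0$, and the first two derivatives of the map and its inverse are bounded by a negative power of the distance to it. In this setting the entropy is the integral of the sum of the positive exponents [KS]. Also, an ergodic component of positive measure with nonzero exponents splits into finitely many cyclically permuted pieces, on each of which the return map is Bernoulli [KS, CH].

In one of our charts, viewed inside a compact algebraic torus, $f_M$ is semialgebraic and is analytic off a closed semialgebraic set of lower dimension. Both conditions hold, the second by Łojasiewicz's inequality. This gives the entropy. Since all powers are ergodic on $\Omega_M$, there is only one cyclic piece, which gives (2). ∎

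*Proof of Theorem B.* Use the charts of $a$ and $b$ alternately, with $p=6$. The two twists generate the mapping class group, so only (H2) needs checking.

On almost every $a$-circle, $\theta_b$ is analytic and nonconstant, and $d\theta_b\ne0$ at every point of the circle. The slope $S=-\partial_I\theta_b/\partial_\varphi\theta_b$ is meromorphic in φ and has a pole where $\theta_b$ is maximal on the circle. So none of its germs is a polynomial. The same holds with $a$ and $b$ exchanged. The rest of the proof of Theorem A applies unchanged. ∎

## References

[Br] R. Brown, *Anosov mapping class actions on the SU(2)-representation variety of a punctured torus*, Ergodic Theory Dynam. Systems 18 (1998).

[CH] N. Chernov and C. Haskell, *Nonuniformly hyperbolic K-systems are Bernoulli*, Ergodic Theory Dynam. Systems 16 (1996).

[FM] B. Farb and D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

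[FGLM1] G. Forni, W. Goldman, S. Lawton and C. Matheus, *Non-ergodicity on SU(2) and SU(3) character varieties of the once-punctured torus*, arXiv:2206.14183.

[FGLM2] G. Forni, W. Goldman, S. Lawton and C. Matheus, *Infinitesimal random dynamics of certain Veech groups on SU(2)-character varieties*, arXiv:2605.11298.

[G1] W. Goldman, *Invariant functions on Lie groups and Hamiltonian flows of surface group representations*, Invent. Math. 85 (1986).

[G2] W. Goldman, *Ergodic theory on moduli spaces*, Ann. of Math. 146 (1997).

[GX] W. Goldman and E. Xia, *Ergodicity of mapping class group actions on SU(2)-character varieties*, arXiv:0901.1402.

[JW] L. Jeffrey and J. Weitsman, *Bohr–Sommerfeld orbits in the moduli space of flat connections and the Verlinde dimension formula*, Comm. Math. Phys. 150 (1992).

[KS] A. Katok and J.-M. Strelcyn, with F. Ledrappier and F. Przytycki, *Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities*, Lecture Notes in Math. 1222, Springer, 1986.

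[O] OpenAI, *Positive metric entropy for the standard map at large parameters*, preprint, September 2026, github.com/openai/math.

[Sa1] F. Saadi, *Non-ergodicity on the SU(2)-character varieties*, arXiv:2404.00372.

[Sa2] F. Saadi, *Pseudo-Anosov action on the SU(2)-character variety of S₂*, arXiv:2505.08105.

[Sl] S. Slijepčević, *Positivity of metric entropy of the standard map at large parameters*, arXiv:2611.09361.
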